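\documentclass{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}

\title{Near-Optimal Edge-Coloring of Multigraphs in\\Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider edge-coloring of multigraphs with $n$ vertices, $m$ edges, maximum degree $\Delta$ and chromatic index $\chi'$. For simple graphs, near-linear time suffices for $(1+\eps)\Delta$ colors deterministically~\cite{EK}, and for $\Delta+1$ colors with randomization~\cite{ABB1}. For multigraphs, the known near-linear time algorithms attain only the bounds of Shannon and Vizing~\cite{ABB1}, which can both be as large as $\frac32\chi'$. Near-optimal colorings can be found in polynomial time~\cite{SS,Jing}, but the known running times are at least quadratic, even when $\Delta$ is a constant.

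We give a deterministic algorithm that uses at most $\max\{\chi',\,(1+\eps)\Delta,\,\Delta+O(\log n)\}$ colors and runs in $m\cdot\poly(\log m/\eps)$ time. We also give a Las Vegas algorithm that uses at most $\max\{\chi',\,(1+\eps)\Delta,\,\Delta+2\}$ colors and runs in $m^{1+o(1)}\cdot\poly(1/\eps)$ expected time. The latter is an almost-linear time asymptotic approximation scheme for all multigraphs, and its output is \emph{optimal} whenever $\chi'\ge\max\{(1+\eps)\Delta,\Delta+2\}$. For $\Delta=m^{o(1)}$ it finds a $(\chi'+2)$-edge-coloring in almost-linear time.

Both algorithms alternate between removing matchings and shrinking dense odd sets. They invoke the Goldberg--Seymour theorem as a black box, and only on very small multigraphs.
\end{abstract}

\section{Introduction}
\subsection{General Multigraphs}
A \emph{$k$-edge-coloring} of a multigraph $G$ is a partition of its edges into $k$ matchings. The least possible $k$ is the \emph{chromatic index} $\chi'$. Parallel edges arise naturally in scheduling, where two parties may have many jobs in common.

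The time complexity of this problem in simple graphs is by now well understood. Duan et al.~\cite{DHZ} obtained $(1+\eps)\Delta$ colors in randomized near-linear time, and Elkin and Khuzman~\cite{EK} did so deterministically, in $O(m\log n/\eps)$ time. Assadi et al.\ then reached $\Delta+1$ colors in randomized $O(m\log\Delta)$ time~\cite{ABB1} and in deterministic $m^{1+o(1)}$ time~\cite{ABB2}.

In a multigraph, $\Delta$ is no longer a good estimate of $\chi'$. Let $e(S)$ be the number of edges inside a vertex set $S$. A matching has at most $(|S|-1)/2$ edges inside a set of odd size, so $\chi'$ is at least the \emph{density}
\[
\Gamma=\max\left\{\frac{2e(S)}{|S|-1}\;:\;|S|\ge3,\ |S|\text{ odd}\right\},
\]
which can be as large as $3\Delta/2$. Nishizeki and Kashiwagi~\cite{NK} achieved $1.1\chi'+0.8$ colors in $O(m(n+\Delta))$ time. Sanders and Steurer~\cite{SS} achieved $(1+\eps)\chi'+O(1/\eps)$ colors in polynomial time. The Goldberg--Seymour conjecture, $\chi'\le\max\{\Delta+1,\lceil\Gamma\rceil\}$, was proved by Chen, Jing and Zang~\cite{CJZ}, and Jing~\cite{Jing} gave a polynomial-time algorithm for this bound.

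The fast algorithms are much less accurate. Assadi et al.~\cite{ABB1} attain in near-linear time Shannon's bound $\lfloor3\Delta/2\rfloor$ and Vizing's bound $\Delta+\mu$, where $\mu$ is the largest edge multiplicity. Each of these bounds can equal $\frac32\chi'$, on the same multigraph. We know of no almost-linear time algorithm with an asymptotic approximation ratio below $\frac32$.

We show that the ratio can be brought arbitrarily close to $1$. For any $\eps\in(0,1]$, our deterministic algorithm uses at most $\max\{\chi',(1+\eps)\Delta,\Delta+O(\log n)\}$ colors and runs in $m\cdot\poly(\log m/\eps)$ time (Theorem~\ref{thm:det}). Our randomized algorithm replaces the term $O(\log n)$ by $2$, and runs in $m^{1+o(1)}\cdot\poly(1/\eps)$ expected time (Theorem~\ref{thm:rand}). In both bounds, the factor $1+\eps$ multiplies $\Delta$ and not $\chi'$. Thus the multigraphs whose chromatic index is substantially larger than $\Delta$ are colored optimally. Table~\ref{tab} compares these results with earlier ones.

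\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}\hline
Reference & Colors & Time & Type\\\hline
\cite{ABB1} & $\min\{\lfloor3\Delta/2\rfloor,\Delta+\mu\}$ & $O(m\log\Delta)$ & Randomized\\\hline
\cite{NK} & $1.1\chi'+0.8$ & $O(m(n+\Delta))$ & Deterministic\\\hline
\cite{SS} & $(1+\eps)\chi'+O(1/\eps)$ & polynomial & Deterministic\\\hline
\cite{Jing} & $\max\{\chi',\Delta+1\}$ & polynomial & Deterministic\\\hline
\textbf{New} & $\max\{\chi',(1+\eps)\Delta,\Delta+O(\log n)\}$ & $m\cdot\poly(\log m/\eps)$ & Deterministic\\\hline
\textbf{New} & $\max\{\chi',(1+\eps)\Delta,\Delta+2\}$ & $m^{1+o(1)}\cdot\poly(1/\eps)$ & Randomized\\\hline
\textbf{New} & $\max\{\chi',\Delta+2\}$ & $m^{1+o(1)}\cdot\poly(\Delta)$ & Randomized\\\hline
\end{tabular}
\caption{Algorithms for edge-coloring multigraphs.}\label{tab}
\end{table}

\subsection{Multigraphs with Bounded Degree}
Simple graphs of bounded degree have been colorable with $\chi'+1$ colors in near-linear time since the work of Gabow et al.~\cite{GNK}. For multigraphs of bounded degree, Dhawan~\cite{Dha} gave linear-time randomized algorithms, again for the bounds of Shannon and Vizing. Taking $\eps=1/\Delta$ in our randomized algorithm gives $\max\{\chi',\Delta+2\}$ colors in $m^{1+o(1)}\cdot\poly(\Delta)$ time. So for $\Delta=m^{o(1)}$, an additive error of $2$ is achievable in almost-linear time. An additive error of $1$ is unavoidable unless $\mathrm P=\mathrm{NP}$~\cite{Hol}.

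Two gaps remain. When $\chi'\le\Delta+1$, our guarantee is one color above the Goldberg--Seymour bound. Also, we do not obtain a constant additive error in almost-linear time when $\Delta$ is polynomial in $m$. The exponents hidden in $\poly(\cdot)$ are large, and we have not tried to reduce them.

Two of the results that we use are preprints: Jing's algorithm~\cite{Jing}, and the almost-linear time algorithm for maximum matching~\cite{OAI}. Theorem~\ref{thm:det} does not use the latter. After Theorem~\ref{thm:rand} we state what that theorem becomes without each of them.

\subsection{Technical Overview}
Suppose that $\Delta$ and $\Gamma$ are both at most $r$. By Edmonds' theorem, some matching covers all vertices of degree $r$. Removing it lowers the degree bound to $r-1$, but the density need not drop. The obstacle to continuing is therefore the appearance of \emph{overfull} sets: odd sets that have too many edges for the remaining colors.

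An overfull set has few outgoing edges. We cut the multigraph along such sets into a \emph{core}, in which each set is shrunk to a vertex, and \emph{pieces}, in each of which the complement of one set is shrunk to a vertex. Colorings of these parts can be merged by permuting colors. If the sets are chosen in the right order, the core has no overfull set, and we can remove another matching from it. A piece can be colored with one spare color by the Goldberg--Seymour theorem, and the same spare color serves at all levels. Two difficulties remain: the sets must be found quickly, and a piece may be too large for a polynomial-time black box.

The deterministic algorithm shrinks only sets that are overfull by a small margin. Such sets are small. We show that each set we need is contained in the region saturated by a local flow from one of its vertices, so all of them can be found in linear time. Because of the margin, the matching may miss a few vertices of degree $r$. We set aside one edge at each such vertex. Exponential weights keep the degree of the set-aside edges logarithmic.

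The randomized algorithm treats large sets as well. It finds all inclusion-minimal sets that are most overfull, using three Gomory--Hu trees. By minimality, deleting \emph{any one} edge inside such a set makes its piece strictly less overfull. The recursion therefore has depth $O(\Delta^2)$, independently of $n$. At any point only $\poly(\Delta)$ edges have to be avoided in order to keep the deleted edges pairwise non-adjacent. Hence either the piece has only $\poly(\Delta)$ edges and goes to the black box, or it has an edge that we may delete. All the deleted edges together need one color.

To handle large degrees we follow Elkin and Khuzman~\cite{EK}: split the edge set repeatedly, and color the parts with disjoint palettes. Our splitting also halves the edge multiplicities, which nearly halves the density. One round of shrinking before the splitting ensures that its error is added to $\Delta$ rather than to $\chi'$.

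\subsection{Related Work}
Kahn~\cite{Kahn} proved the Goldberg--Seymour bound asymptotically. Scheide~\cite{Sch} and Chen, Yu and Zang~\cite{CYZ} obtained $\max\{\lceil\Gamma\rceil,\Delta+O(\sqrt\Delta)\}$ colors in polynomial time. Chen et al.~\cite{CHYZ} announced an $O(n^5m^3)$-time algorithm for the exact bound; Jing~\cite{Jing} disputes one step of its proof, and we do not use it.

Cutting a multigraph along odd sets and merging the colorings is classical; see Seymour~\cite{Sey} and Marcotte~\cite{Mar}. The closest precedent for our method is the work of Plantholt~\cite{Pla}, who combined matching removal with the shrinking of overfull sets to bound $\chi'-\max\{\Delta,\Gamma\}$ logarithmically. Our contribution is to organize such a recursion so that it runs in almost-linear time and loses only two colors.

Several of our steps use familiar ideas. Lemma~\ref{lem:anchor} is an uncrossing argument of the kind used for minimum odd cuts~\cite{PR,GR}. Ahn and Guha~\cite{AG} find small violated odd sets in near-linear time in the context of $b$-matching. Flows that stay local because every vertex is a sink appear in~\cite{OZ}, and exponential weights for load balancing appear in~\cite{AAF}.

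\subsection{Structure of the Paper}
Section~\ref{sec:pre} fixes notation and lists the results that we use. Section~\ref{sec:det} develops the shrinking step, the reduction to small degrees, and the deterministic algorithm. Section~\ref{sec:rand} lowers the additive term to $2$. Two routine lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}
Multigraphs are loopless and are given by listing all their edges. We discard isolated vertices of the input, so that $n\le2m$. The model is the word RAM with $\Theta(\log m)$-bit words. A vertex set is \emph{odd} if its size is odd, and $\partial X$ is the set of edges with exactly one end in $X$. We put $\Gamma=0$ when there are fewer than three vertices.

Let $H=(V,E)$ be a multigraph and let $\rho\ge\Delta(H)$ be a positive real. The network $H^\rho$ consists of $H$, with unit capacities, and a new vertex $z$ joined to each $v\in V$ by an edge of capacity $\rho-\deg(v)$. For $X\subseteq V$, the capacity of the cut defined by $X$ is
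\begin{equation}\label{eq:f}
f_\rho(X)=|\partial X|+\sum_{v\in X}(\rho-\deg(v))=\rho|X|-2e(X).
\end{equation}
We omit the subscript when it is clear. As a cut function, $f$ satisfies
\begin{align}
f(X\cap Y)+f(X\cup Y)&\le f(X)+f(Y),\label{eq:sub}\\
f(X\setminus Y)+f(Y\setminus X)&\le f(X)+f(Y).\label{eq:posi}
\end{align}

\begin{definition}[Overfull set]
An odd set $S$ is \emph{$\rho$-overfull} if $f_\rho(S)<\rho$, that is, if $2e(S)>\rho(|S|-1)$.
\end{definition}

A single vertex has $f_\rho=\rho$, so overfull sets have at least three vertices. There is no $\rho$-overfull set if and only if $\Gamma(H)\le\rho$.

\begin{definition}[Admissible multigraph]
For an integer $r\ge0$, a multigraph $H$ is \emph{$r$-admissible} if $\Delta(H)\le r$ and $\Gamma(H)\le r+1$.
\end{definition}

\begin{theorem}[Goldberg--Seymour bound]\label{thm:gs}
Every multigraph has a $\max\{\Delta+1,\lceil\Gamma\rceil\}$-edge-coloring~\cite{CJZ}, and one can be computed in polynomial time~\cite[Theorem 1.1]{Jing}. In particular, $r+1$ colors suffice for an $r$-admissible multigraph.
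\end{theorem}

A \emph{Gomory--Hu tree} of a network is a weighted tree on its vertices with the following properties. The weight of each tree edge is the capacity of the cut obtained by deleting that edge from the tree. For any two vertices, a lightest edge on the tree path between them defines a minimum cut between them.

\begin{theorem}[Matchings and cuts]\label{thm:tools}
\leavevmode
\begin{enumerate}
\item[(1)] \cite{Edm} If $\Delta(H),\Gamma(H)\le\rho$, then the vector assigning $1/\rho$ to every edge is a convex combination of incidence vectors of matchings.
\item[(2)] \cite{PR} An odd set minimizing $f_\rho$ can be found with $\poly(n)$ arithmetic operations, given the table of edge multiplicities.
\item[(3)] \cite{DP} A $(1-\delta)$-approximate maximum weight matching can be found deterministically in $O(m\delta^{-1}\log\delta^{-1})$ time.
\item[(4)] \cite{COS} A bipartite multigraph can be $\Delta$-edge-colored deterministically in $O(m\log\Delta)$ time.
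\item[(5)] \cite{AKL} A Gomory--Hu tree of a network with polynomially bounded integer capacities can be found deterministically in $(n+m)^{1+o(1)}$ time.
\item[(6)] \cite{OAI} A randomized algorithm running in $(n+m)^{1+o(1)}$ time finds a maximum matching of a simple graph with probability at least $2/3$.
\end{enumerate}
\end{theorem}

Parts (5) and (6) are used only in Section~\ref{sec:rand}.

\section{Deterministic Edge-Coloring in Near-Linear Time}\label{sec:det}
\subsection{The Shrinking Problem}
Fix $H=(V,E)$ and $\rho\ge\Delta(H)$. We want to cut overfull sets out of $H$ without creating new ones.

\begin{definition}[Greedy sequence, core and pieces]
A sequence $S_1,\dots,S_j$ of $\rho$-overfull sets is \emph{$\rho$-greedy} if each $S_i$ minimizes $f_\rho$ among the odd sets disjoint from $S_1\cup\dots\cup S_{i-1}$. It is \emph{complete} if every $\rho$-overfull set meets some $S_i$.

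The \emph{core} is obtained from $H$ by shrinking each $S_i$ to a new vertex. For $S=S_i$, the \emph{piece} $H_S$ is obtained from $H$ by shrinking $V\setminus S$ to a new vertex; if $S=V$ then $H_S=H$. Loops are deleted, and all other edges keep their identity.
\end{definition}

\begin{lemma}[Properties of shrinking]\label{lem:shrink}
For a $\rho$-greedy sequence $S_1,\dots,S_j$ the following hold.
\begin{enumerate}
\item[(a)] New vertices have degree less than $\rho$. Other vertices keep their degrees.
\item[(b)] No $\rho$-overfull set of the core or of a piece contains a new vertex. Hence these multigraphs have density at most $\max\{\Gamma(H),\rho\}$. If the sequence is complete, the core has density at most $\rho$.
\item[(c)] Partial $k$-edge-colorings of the core and the pieces can be merged, in $O(m+jk)$ time, into a partial $k$-edge-coloring of $H$. An edge is left uncolored only if it is uncolored in one of the given colorings.
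\end{enumerate}
\end{lemma}

\begin{proof}
(a) The degree of a new vertex is $|\partial S_i|\le f(S_i)<\rho$, for some $i$.

(b) For the core, shrink the sets one at a time. Suppose that the claim holds just before $S=S_i$ is shrunk. Then $S$ minimizes $f$ over all odd sets of the current multigraph. Let $s$ be the vertex that replaces $S$, and let $f'$ be the function~\eqref{eq:f} after the shrinking. Sets avoiding $s$ keep their values. For an even set $X$ avoiding $s$, the set $X\cup\{s\}$ spans $e(X\cup S)-e(S)$ edges. Since $X\cup S$ is odd,
\[
f'(X\cup\{s\})=\rho+f(X\cup S)-f(S)\ge\rho .
\]

Now let $o$ be the new vertex of a piece $H_S$, and let $f'$ refer to $H_S$. Let $X\subseteq S$ be even, and put $\sigma=\sum_{v\in X}(\rho-\deg(v))\ge0$. The edges leaving $X\cup\{o\}$ are those of $\partial(S\setminus X)$, and $o$ has degree $|\partial S|$. By~\eqref{eq:f},
\[
f'(X\cup\{o\})=|\partial(S\setminus X)|+\sigma+\rho-|\partial S|=\rho+f(S\setminus X)-f(S)+2\sigma\ge\rho,
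\]
because $S\setminus X$ is an odd subset of $S$. The density bounds follow, as a set without new vertices spans the same edges as in $H$.

(c) If an edge is uncolored in one of the colorings, uncolor it in all of them. The colored edges of $\partial S_i$ have distinct colors in the core, and also in $H_{S_i}$. Permute the colors of $H_{S_i}$ so that the two colorings agree on these edges. After doing so for every $i$, all the colorings are consistent. Their union is proper, because every vertex of $H$ appears with all its edges in the core or in a piece.
\end{proof}

The next lemma lets us replace the parity constraint by the choice of a single vertex.

\begin{lemma}[Anchors]\label{lem:anchor}
Let $S$ be an odd set.
\begin{enumerate}
\item[(a)] If $f(X)\ge f(S)$ for all odd $X\subsetneq S$, then there is a vertex $a\in S$ such that $f(X)\ge f(S)$ for all $X\subsetneq S$ containing $a$. We call $a$ an \emph{anchor} of $S$.
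\item[(b)] The same statement holds with both inequalities strict. We then call $a$ a \emph{strict anchor}.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $X\subsetneq S$ \emph{light} if $f(X)<f(S)$ in case (a), or if $f(X)\le f(S)$ in case (b). If the required vertex does not exist, then the light sets cover $S$. Choose such a cover with the least sum of sizes. Suppose that two members $X,Y$ intersect. By~\eqref{eq:posi}, $f(X\setminus Y)\le f(X)$ or $f(Y\setminus X)\le f(Y)$. So one of them can be replaced by a smaller light set while keeping a cover, a contradiction. The cover is therefore a partition of $S$. One of its parts is odd, contrary to the hypothesis.
\end{proof}

\begin{lemma}[Computing a greedy sequence]\label{lem:local}
Let $D$ and $q\ge1$ be integers such that $\Delta(H)\le D<\rho$ and $q\rho$ is an integer. Let $\tau=\rho/(\rho-D)$. Every $\rho$-overfull set has fewer than $\tau$ vertices, and a complete $\rho$-greedy sequence can be computed deterministically in $m\cdot\poly(q\tau)$ time.
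\end{lemma}

\begin{proof}
Every edge to $z$ has capacity at least $\rho/\tau$, so $f(X)\ge|X|\rho/\tau$ for all $X$. This gives the size bound. If $a$ belongs to an overfull set $S$, then
\[
2\rho/\tau\le f(S\setminus\{a\})\le f(S)-\rho+2\deg(a)<2\deg(a).
\]
Call $a$ a \emph{candidate} if $\deg(a)>\rho/\tau$. There are at most $2m\tau/\rho$ candidates.

\emph{Local flows.} For each candidate $a$, compute a maximum flow from $a$ to $z$ in $H^\rho$. Call a vertex \emph{saturated} if its edge to $z$ is saturated, and let $W_a$ be the final set of saturated vertices. The flow has value at most $f(\{a\})=\rho$, so $|W_a|\le\tau$.

To compute the flow, merge parallel edges and augment by $1/q$ at a time. Use only paths that go directly to $z$ from their first unsaturated vertex; such a path exists whenever an augmenting path does. Saturated vertices stay saturated. Keep a table of residual capacities between saturated vertices. For each of them, also keep a list of the unsaturated neighbors to which it has positive residual capacity. Rebuild these data, in $O(\tau D+\tau^2)$ time, whenever a vertex becomes saturated. Between rebuildings the lists only shrink, and an augmentation takes $O(\tau^2)$ time. There are at most $q\rho$ augmentations. So one flow takes $q\rho\cdot\poly(\tau)$ time, and all the flows take $mq\cdot\poly(\tau)$ time.

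\emph{If $a$ is an anchor of an overfull set $S$, then $S\subseteq W_a$.} Indeed, let $X\ni a$ define a minimum $a$--$z$ cut. We have $f(S\cap X)\ge f(S)$, so~\eqref{eq:sub} gives $f(S\cup X)\le f(X)$. Thus $S\cup X$ also defines a minimum cut. All edges leaving it are saturated, including those from $S$ to $z$.

\emph{Choosing the sets.} Call a set \emph{free} if it is disjoint from all sets chosen so far. Perform stages $\gamma=0,\frac1q,\dots,\rho-\frac1q$. In stage $\gamma$, go over the candidates $a$. As long as $W_a$ has a free odd subset $S$ with $f(S)\le\gamma$, choose one. This is tested by applying Theorem~\ref{thm:tools}(2) to the multigraph induced by the free vertices of $W_a$.

We claim that all free odd sets have $f\ge\gamma$ when stage $\gamma$ starts, and $f>\gamma$ when it ends. The first statement is trivial for $\gamma=0$. For later stages it follows from the second, since all values of $f$ are multiples of $1/q$. Suppose that a free odd set $S$ has $f(S)=\gamma$ at the end of the stage. Its subsets are free, so by Lemma~\ref{lem:anchor}(a) it has an anchor $a$. Then $a$ is a candidate and $S\subseteq W_a$, so the processing of $a$ could not have ended. This proves the claim, and shows that the sequence is greedy and complete.

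There are at most $q\rho\cdot2m\tau/\rho$ unsuccessful tests and at most $m$ successful ones. Each takes $\poly(\tau)$ time.
\end{proof}

\subsection{The Algorithm}
The algorithm consists of two procedures. The first colors admissible multigraphs of small degree. The second reduces the general problem to that case.

\medskip\noindent\textbf{Small degrees.}
Let $G$ be a $d$-admissible multigraph, let $B\ge2$ be an integer, and put $q=4d^2B$. Algorithm~\ref{alg:approx} is called with $(G,d)$. It colors some edges with colors $0,\dots,d$, and \emph{sets aside} the others. Every edge in a recursive call is an edge of $G$, and has two \emph{original ends} in $V(G)$.

The \emph{load} $\ell(x)$ of $x\in V(G)$ is the number of edges with original end $x$ that have been set aside so far. The \emph{price} of an edge with original ends $x,y$ is $B^{\ell(x)}+B^{\ell(y)}$. For a vertex $v$ of the current core $C$, let $w(v)$ be the total price of its edges if $\deg_C(v)=r$, and let $w(v)=0$ otherwise. An edge $uv$ of $C$ has weight $w(u)+w(v)$.

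\begin{algorithm}[h]
\caption{Procedure \textsc{Approximate-Peeling}$(H,r)$}\label{alg:approx}
\begin{algorithmic}[1]
\State \textbf{if} $r=0$ \textbf{then return}
\State compute a complete $(r+1/q)$-greedy sequence of $H$, with core $C$
\State color each piece with colors $0,\dots,r$, using Theorem~\ref{thm:gs}
\State find a $(1-1/q)$-approximate maximum weight matching of $C$
\State extend it to a maximal matching $M$ of $C$, and give $M$ color $r$
\State let $U$ be the set of vertices of degree $r$ in $C$ that $M$ misses
\State find a matching $M'$ of $C$ consisting of one edge at each vertex of $U$, and set it aside
\State call \textsc{Approximate-Peeling}$(C-M-M',\,r-1)$
\State merge the colorings of $C$ and of the pieces, using Lemma~\ref{lem:shrink}(c)
\end{algorithmic}
\end{algorithm}

\noindent\textbf{Arbitrary degrees.}
We need two more subroutines. Their proofs are in Appendix~\ref{app}.

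\begin{lemma}[Splitting]\label{lem:split}
Let $\Delta(H),\Gamma(H)\le\rho$, and let $h\ge1$ be an integer with $x=\rho/2^h\ge1$. In $O(mh)$ time one can partition the edges of $H$ into $2^h$ multigraphs, each $\lfloor x+4\sqrt x\rfloor$-admissible.
\end{lemma}

\begin{lemma}[Multigraphs with few vertices]\label{lem:few}
Let $P$ have $p$ vertices, and let $k$ be an integer with $k>\Delta(P)$ and $k\ge\Gamma(P)$. A $k$-edge-coloring of $P$ can be found deterministically in time
\[
O(|E(P)|)+\poly\left(p,\ \frac{k}{k-\Delta(P)},\ \log k\right).
\]
\end{lemma}

Say that an algorithm $\mathcal A$ has \emph{surplus} $c$, for an integer $c\ge2$, if it colors every $d$-admissible multigraph on at most $n$ vertices with $d+c$ colors, given $d$. Algorithm~\ref{alg:main} uses such an algorithm to color an arbitrary $n$-vertex multigraph.

\begin{algorithm}[h]
\caption{Procedure \textsc{Multigraph Edge-Coloring}$(G,\eps,\mathcal A)$}\label{alg:main}
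\begin{algorithmic}[1]
\State $s\gets\max\{c,\lfloor\eps\Delta\rfloor\}$;\quad $\rho\gets\Delta+1+\lfloor(s-c)/2\rfloor$;\quad $t\gets3/\eps$;\quad $x_0\gets256t^2+4ct$
\State compute a complete $\rho$-greedy sequence of $G$, with core $C$
\State let $k\ge\Delta+s$ be the least integer such that every piece has density at most $k$
\State color each piece with $k$ colors, using Lemma~\ref{lem:few}
\If{$\rho<2x_0$}
\State color $C$ by $\mathcal A$, with $d=\rho-1$
\Else
\State choose $h$ with $x_0\le\rho/2^h<2x_0$, and split $C$ using Lemma~\ref{lem:split}
\State color the $2^h$ parts by $\mathcal A$, with disjoint palettes
\EndIf
\State merge the colorings of $C$ and of the pieces, using Lemma~\ref{lem:shrink}(c)
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Algorithm}

\begin{lemma}[Properties of Procedure \textsc{Approximate-Peeling}]\label{lem:approx}
A $d$-admissible multigraph can be colored with $d+2+2\lfloor\log_B(3n)\rfloor$ colors, deterministically, in $m\cdot\poly(dB)$ time.
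\end{lemma}

\begin{proof}
We first show by induction that $H$ is $r$-admissible in every call. Let $\rho=r+1/q$. By Lemma~\ref{lem:shrink}, the pieces are $r$-admissible, so line 3 is valid. The same lemma gives $\Delta(C)\le r$ and $\Gamma(C)\le\rho$.

Since $M$ is maximal, $U$ is independent. The edges at $U$ thus form a bipartite multigraph of maximum degree at most $r$, in which every vertex of $U$ has degree $r$. Any color class of an $r$-edge-coloring of it can serve as $M'$.

The multigraph $H'=C-M-M'$ has maximum degree at most $r-1$. Consider an odd set $S$ in $H'$. If $|S|\ge r$, then $2e(S)\le(r-1)|S|\le r(|S|-1)$. If $|S|<r$, then $|S|<q$, and
\[
2e(S)\le\rho(|S|-1)<r(|S|-1)+1 .
\]
By integrality, $2e(S)\le r(|S|-1)$ in this case too. So $H'$ is $(r-1)$-admissible. It follows that a call with parameter $r$ properly colors all edges that are not set aside, using colors $0,\dots,r$.

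Next we bound the loads. Let $\Phi=\sum_{x\in V(G)}B^{\ell(x)}$, which is initially $n$. The total price of all edges of $G$ is at most $d\Phi$. So $W=\sum_vw(v)$ is at most $2d\Phi$. The vector in Theorem~\ref{thm:tools}(1) has weight $(r/\rho)W\ge(1-1/q)W$, and hence so does some matching of $C$. Therefore $M$ has weight at least $(1-2/q)W$. The weight of a matching is the sum of $w$ over the vertices it covers, so
\[
\sum_{v\in U}w(v)\le\frac{2W}{q}\le\frac{4d\Phi}{q}=\frac{\Phi}{dB}.
\]
This also bounds the total price of $M'$. As $M'$ is a matching in $C$, it is a matching in $G$. Setting it aside thus raises $\Phi$ by $B-1$ times its price, which is at most $\Phi/d$. At the end $\Phi\le(1+1/d)^dn\le3n$, so every load is at most $L=\lfloor\log_B(3n)\rfloor$. We color the set-aside edges greedily with $2L$ new colors, in $O(md)$ time.

For the running time, apply Lemma~\ref{lem:local} with $D=r$ and $\tau=qr+1$. Line 2 takes $m\cdot\poly(dB)$ time, and yields at most $m$ pieces, each of size $\poly(dB)$. So line 3 takes $m\cdot\poly(dB)$ time as well. The same holds for the other lines, by Theorem~\ref{thm:tools}(3,4). There are $d$ nontrivial calls.
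\end{proof}

\begin{lemma}[Properties of Procedure \textsc{Multigraph Edge-Coloring}]\label{lem:reduce}
Let $\mathcal A$ have surplus $c$, and let $0<\eps\le1$. Algorithm~\ref{alg:main} colors $G$ with at most
\[
\max\{\lceil\Gamma\rceil,\ \lfloor(1+\eps)\Delta\rfloor,\ \Delta+c\}
\]
colors. It calls $\mathcal A$ with $d=O(\eps^{-2}+c/\eps)$, on multigraphs with at most $m$ edges in total. Its other steps are deterministic and take $m\cdot\poly(c\log m/\eps)$ time.
\end{lemma}

\begin{proof}
Since $s\ge\eps\Delta/2$, we have $\Delta+s\le ts$. Since $2\le c\le s$, we also have
\begin{equation}\label{eq:rho}
\frac{s}{2c}\le\frac{s-c+1}{2}\le\rho-\Delta\le\frac s2 .
\end{equation}
So Lemma~\ref{lem:local} applies with $D=\Delta$, $q=1$ and $\tau\le2ct$. Each piece has at most $2ct+1$ vertices. An overfull set spans more than $\rho$ edges, so there are at most $m/\rho$ pieces.

By Lemma~\ref{lem:shrink}(b), $k\le\max\{\lceil\Gamma\rceil,\Delta+s\}$, which is the claimed bound. In particular $k=O(\Delta+c)$. We find $k$ by binary search, applying Theorem~\ref{thm:tools}(2) to each piece. A piece $P$ has $\Delta(P)<\rho\le\Delta+s/2$. As $k\ge\Delta+s$,
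\[
\frac{k}{k-\Delta(P)}\le\frac{\Delta+s}{s/2}\le2t .
\]
Thus lines 2--4 and the final merging fit within the time bound. So does the splitting, since $h=O(\log m)$.

It remains to check that the core receives at most $\Delta+s$ colors. By Lemma~\ref{lem:shrink}, it is $(\rho-1)$-admissible. If $\rho<2x_0$, it receives $\rho-1+c\le\Delta+s$ colors. Otherwise let $x=\rho/2^h\ge x_0$. The number of colors is at most
\[
2^h(x+4\sqrt x+c)=\rho\left(1+\frac4{\sqrt x}+\frac cx\right)\le\rho+\frac{\rho}{2t}\le\rho+\frac s2\le\Delta+s,
\]
where we used $\rho\le ts$ and~\eqref{eq:rho}. In both cases $d=O(x_0)$.
\end{proof}

We now use Lemma~\ref{lem:approx} as the algorithm $\mathcal A$, and recall that $\lceil\Gamma\rceil\le\chi'$.

\begin{theorem}[Deterministic trade-off]\label{thm:det}
Let $G$ be a multigraph with $n$ vertices and $m$ edges, let $0<\eps\le1$, and let $B\ge2$ be an integer. An edge-coloring of $G$ with at most
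\[
\max\{\chi',\ (1+\eps)\Delta,\ \Delta+2+2\log_B(3n)\}
\]
colors can be computed deterministically in $m\cdot\poly(B\log m/\eps)$ time.
\end{theorem}

The choice $B=2$ gives the result stated in the introduction. The choice $B=\lceil n^\delta\rceil$ gives the additive term $O(1/\delta)$ in $m^{1+O(\delta)}\cdot\poly(1/\eps)$ time, for any constant $\delta>0$.

\section{Edge-Coloring with Two Extra Colors}\label{sec:rand}
In this section we construct an algorithm with surplus $2$. It shrinks overfull sets of all sizes, so Lemma~\ref{lem:local} no longer applies.

\subsection{The Critical Sets Problem}
Let $H=(V,E)$ have $n$ vertices, let $r\ge\Delta(H)$ be a positive integer, and write $f=f_r$. Let $\gamma=\gamma_r(H)$ be the minimum of $f$ over all odd sets. Then $\gamma\in\{0,\dots,r\}$, and $\gamma=r$ exactly when $\Gamma(H)\le r$.

\begin{definition}[Critical set]
Suppose that $\gamma<r$. A set is \emph{critical} if it is inclusion-minimal among the odd sets $S$ with $f(S)=\gamma$.
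\end{definition}

\begin{lemma}[Critical sets are not crossed]\label{lem:cross}
If $S$ is critical and $X$ is an odd set with $f(X)=\gamma$, then $S\subseteq X$ or $S\cap X=\emptyset$. Hence the critical sets are pairwise disjoint, and in any order they form an $r$-greedy sequence.
\end{lemma}

\begin{proof}
If $S\cap X$ is odd, then so is $S\cup X$. Then~\eqref{eq:sub} gives $f(S\cap X)\le\gamma$, so $S\cap X=S$. Otherwise $S\setminus X$ and $X\setminus S$ are odd. Then~\eqref{eq:posi} gives $f(S\setminus X)\le\gamma$, so $S\setminus X=S$.
\end{proof}

A Gomory--Hu tree of $H^r$ displays some minimum odd cut~\cite{PR}, but it need not display the critical sets. Two further trees do.

\begin{lemma}[Computing the critical sets]\label{lem:critical}
The value $\gamma$ and, if $\gamma<r$, all critical sets can be computed deterministically in $(nr)^{1+o(1)}$ time.
\end{lemma}

\begin{proof}
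Compute a Gomory--Hu tree $T$ of $H^r$, rooted at $z$. For a tree edge $g$, let $X_g\subseteq V$ be the set of vertices below it, so that $g$ has weight $f(X_g)$. Call $g$ \emph{odd} if $X_g$ is odd.

A set $S\subseteq V$ is the symmetric difference of the sets $X_g$ over the tree edges $g$ with exactly one end in $S$. Each of these edges has weight at most $f(S)$, because $S$ separates its ends. If $S$ is odd, at least one of these edges is odd. Therefore $\gamma$ is the least weight of an odd tree edge. Assume from now on that $\gamma<r$.

Delete from $T$ the edges of weight less than $\gamma$, and call the vertex sets of the components \emph{classes}. A set \emph{splits} a class if it contains some but not all of its vertices. We use two facts.
\begin{itemize}
\item A set $X\subseteq V$ that splits a class has $f(X)\ge\gamma$.
\item For any two classes there is a set $Y\subseteq V$, with $f(Y)<\gamma$, that contains one of them and is disjoint from the other.
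\end{itemize}
In each class $K$ that contains an odd tree edge of weight $\gamma$, select one such edge, and denote its ends by $b_K^1,b_K^2$. For $i=1,2$, let $R_i$ consist of $z$ and all the vertices $b_K^i$.

Fix a critical set $S$, and a strict anchor $a$ of $S$ (Lemma~\ref{lem:anchor}(b)). As shown above, some odd tree edge of weight $\gamma$ has exactly one end in $S$. Let $K$ be its class. Then $S$ splits $K$, and $K$ has a selected edge.

\emph{Step 1: $S$ splits no other class.} Suppose that it splits $K'\ne K$, and take a set $Y$ as above for $K$ and $K'$. Then $S\cap Y$ splits the class inside $Y$, and $S\cup Y$ splits the other one. By~\eqref{eq:sub}, $2\gamma\le f(S)+f(Y)<2\gamma$, a contradiction.

\emph{Step 2: $S\cap R_i=\emptyset$ for some $i$.} For a selected edge $g$, the set $X_g$ contains exactly one end of $g$. By Lemma~\ref{lem:cross}, $S$ cannot contain both ends. Together with Step 1, this shows that $S$ is disjoint from every class other than $K$ that has a selected edge. It also shows that $b_K^i\notin S$ for some $i$. Fix this $i$.

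\emph{Step 3: $a\in K$.} Otherwise, take a set $Y$ as above for $K$ and the class of $a$. If $a\in Y$, then $f(S\cap Y)\ge\gamma$ since $a$ is an anchor, and $S\cup Y$ splits $K$. This contradicts~\eqref{eq:sub}. If $a\notin Y$, then $f(S\setminus Y)\ge\gamma$ since $a$ is an anchor, and $Y\setminus S$ splits $K$. This contradicts~\eqref{eq:posi}.

\emph{Step 4: if $a\in X\subseteq V\setminus R_i$, then $f(X)\ge\gamma$, with equality only if $S\subseteq X$.} Both $X$ and $S\cup X$ contain $a$ and miss $b_K^i$. So both split $K$, and have $f\ge\gamma$. If $f(X)=\gamma$, then~\eqref{eq:sub} gives $f(S\cap X)\le\gamma$. As $a$ is a strict anchor, $S\cap X=S$.

We can now describe the algorithm. For $i=1,2$, form a network $N_i$ from $H^r$ as follows. Identify $R_i$ with $z$, multiply all capacities by $n+1$, and add an edge of capacity $1$ from every other vertex to $z$. The cut defined by $X\subseteq V\setminus R_i$ has capacity $(n+1)f(X)+|X|$. Compute a Gomory--Hu tree of $N_i$, rooted at $z$. Among the vertex sets below its edges, consider the odd ones with $f=\gamma$, and let $\mathcal F_i$ consist of the inclusion-minimal ones. The members of $\mathcal F_i$ are disjoint, and can be read off the weighted tree in $O(n)$ time.

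By Step 4, every critical set $S$ is the unique minimum $a$--$z$ cut of $N_i$, for its own $a$ and $i$. Hence it lies in $\mathcal F_1\cup\mathcal F_2$. Every other member of $\mathcal F_1\cup\mathcal F_2$ properly contains a critical set. So we scan the members in order of increasing size, and keep those that are disjoint from all members kept earlier. This takes $O(n)$ time and keeps exactly the critical sets.
\end{proof}

\subsection{An Edge-Coloring Algorithm with Surplus Two}
Let $G$ be $d$-admissible. For $F\subseteq E(G)$, let $N(F)$ be the set of edges that share an original end with an edge of $F$. Then $F\subseteq N(F)$ and $|N(F)|\le2d|F|$.

Algorithm~\ref{alg:exact} receives a set $Z\subseteq E(G)$ of edges that it may not set aside. We call it with $(G,d,\emptyset)$. When it returns, we give color $d+1$ to all the edges that were set aside.

\begin{algorithm}[h]
\caption{Procedure \textsc{Exact-Peeling}$(H,r,Z)$}\label{alg:exact}
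\begin{algorithmic}[1]
\State \textbf{if} $r=0$ \textbf{then return}
\If{$\gamma_r(H)=r$}
\State find a matching $M$ covering all vertices of degree $r$, and give it color $r$\label{ln:match}
\State call \textsc{Exact-Peeling}$(H-M,\,r-1,\,Z)$
\Else
\State compute the critical sets of $H$, and the core $C$ and the pieces that they define
\State call \textsc{Exact-Peeling}$(C,r,Z)$
\For{each critical set $S$}
\State $Z_S\gets Z\cup N(\partial S)$
\If{$E(H_S)\subseteq Z_S$}
\State color $H_S$ with colors $0,\dots,r$, using Theorem~\ref{thm:gs}\label{ln:box}
\Else
\State choose any $e\in E(H_S)\setminus Z_S$, and set it aside
\State call \textsc{Exact-Peeling}$(H_S-e,\,r,\,Z_S\cup N(\{e\}))$
\EndIf
\EndFor
\State merge the colorings of $C$ and of the pieces, using Lemma~\ref{lem:shrink}(c)
\EndIf
\end{algorithmic}
\end{algorithm}

Since $\partial S\subseteq Z_S$, every edge of $H_S$ outside $Z_S$ has both ends in $S$.

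\begin{lemma}[Size of the recursion]\label{lem:depth}
In every call, $H$ is $r$-admissible. The recursion has at most $(d+1)^2$ levels, every set $Z_S$ has $O(d^4)$ edges, and the multigraphs of all calls have $O(nd^4)$ vertices in total.
\end{lemma}

\begin{proof}
Suppose first that $\gamma_r(H)=r$. Apply Theorem~\ref{thm:tools}(1) with $\rho=r$. At a vertex of degree $r$ the entries of the vector sum to $1$, so every matching with a positive coefficient covers this vertex. Hence $M$ exists. We have $\Delta(H-M)\le r-1$ and $\Gamma(H-M)\le r$, as required.

Suppose now that $\gamma=\gamma_r(H)<r$. By Lemmas~\ref{lem:cross} and~\ref{lem:shrink}, the core and the pieces are $r$-admissible, and their $r$-overfull sets contain no new vertices. An overfull set of $C$ is thus disjoint from all critical sets. Every odd set with $f=\gamma$ contains a critical set, so $\gamma_r(C)>\gamma$. An overfull set of $H_S-e$ is overfull in $H_S$, so it is a subset of $S$. A proper odd subset of $S$ has $f>\gamma$ by minimality, and deleting $e$ raises $f(S)$ to $\gamma+2$. So $\gamma_r(H_S-e)>\gamma$.

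Every recursive call therefore either lowers $r$, or keeps $r$ and raises $\gamma_r\in\{0,\dots,r\}$. This bounds the number of levels. Since $|\partial S|<r\le d$, each level adds at most $2d^2$ edges to $Z$.

Finally, give a call the \emph{size} $\max\{|V(H)|-2,0\}$. If $V(H)$ is itself critical, the core is a single vertex and the piece is $H$. Otherwise the core has at least two vertices, and
\[
(|V(C)|-2)+\sum_S(|V(H_S)|-2)=|V(H)|-2 .
\]
So the sizes on each level sum to at most $n$. It follows that the calls with at least three vertices have $O(nd^2)$ vertices in total. Each of them has at most one child with fewer than three vertices. Such a child has no overfull sets, so its descendants form a path of at most $d$ further calls.
\end{proof}

\begin{lemma}[Proper edge-coloring]\label{lem:proper}
The edges that are set aside form a matching in $G$. Hence the algorithm computes a $(d+2)$-edge-coloring of $G$.
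\end{lemma}

\begin{proof}
Consider two steps that set aside edges $e$ and $e'$. Suppose that one of them, say the second, occurs within the recursive call made right after the first. In that call and all its descendants $Z\supseteq N(\{e\})$, so $e'\notin N(\{e\})$.

Otherwise there is a call, on a multigraph $H$, such that the two steps occur while processing two different parts of $H$. Here a part is the core or a piece. At least one of the two parts is a piece; say that $e$ is set aside while processing $H_S$. Then $e\notin Z_S$, so $e$ has both ends in $S$, and $e\notin N(\partial S)$. The edge $e'$ belongs to another part, so it does not have both ends in $S$.

Suppose that $e$ and $e'$ share an original end. Since $H$ is obtained from $G$ by identifying vertices and deleting edges, they also share an end in $H$. This end lies in $S$, so $e'\in\partial S$. But then $e\in N(\partial S)$, a contradiction.

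By induction and Lemma~\ref{lem:shrink}(c), a call with parameter $r$ properly colors all edges that are not set aside, using colors $0,\dots,r$. The matching of set-aside edges gets color $d+1$.
\end{proof}

\begin{lemma}[Running time of Procedure \textsc{Exact-Peeling}]\label{lem:time}
The expected running time is $m^{1+o(1)}\cdot\poly(d)$.
\end{lemma}

\begin{proof}
To implement line~\ref{ln:match}, take two copies of the simple graph underlying $H$. Join the two copies of every vertex whose degree in $H$ is less than $r$. This graph has a perfect matching, because $M$ exists. Conversely, the restriction of any perfect matching to one copy can serve as $M$. We repeat the algorithm of Theorem~\ref{thm:tools}(6) until it returns a perfect matching. The expected number of repetitions is at most $3/2$.

By Lemma~\ref{lem:depth}, line~\ref{ln:box} is applied only to pieces with $O(d^4)$ edges, so it takes $\poly(d)$ time. Together with Lemma~\ref{lem:critical}, this shows that a call takes $|V(H)|^{1+o(1)}\cdot\poly(d)$ expected time, not counting its recursive calls. We sum over all calls using Lemma~\ref{lem:depth}.
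\end{proof}

Thus we have an algorithm with surplus $c=2$. Using it in Lemma~\ref{lem:reduce} gives our main result.

\begin{theorem}[Randomized trade-off]\label{thm:rand}
Let $G$ be a multigraph with $m$ edges, and let $0<\eps\le1$. A Las Vegas algorithm computes an edge-coloring of $G$ with at most
\[
\max\{\chi',\ (1+\eps)\Delta,\ \Delta+2\}
\]
colors in $m^{1+o(1)}\cdot\poly(1/\eps)$ expected time.
\end{theorem}

This algorithm applies Theorem~\ref{thm:gs} only to multigraphs with $\poly(1/\eps)$ edges. One can therefore replace Jing's algorithm by exhaustive search and rely only on the existence theorem of~\cite{CJZ}. The time becomes $m^{1+o(1)}\cdot2^{\poly(1/\eps)}$, which is still almost-linear for every fixed $\eps$. Randomness enters only through Theorem~\ref{thm:tools}(6). With the $O(m\sqrt n)$-time matching algorithm of Micali and Vazirani~\cite{MV} in its place, the algorithm is deterministic and takes $m^{3/2}\cdot\poly(1/\eps)$ time.

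Finally, we set $\eps=1/\Delta$.

\begin{corollary}[Two extra colors]
Every multigraph can be edge-colored with at most $\max\{\chi',\Delta+2\}$ colors in $m^{1+o(1)}\cdot\poly(\Delta)$ expected time.
\end{corollary}

\appendix
\section{Deferred Proofs from Section~\ref{sec:det}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
To split a multigraph in two, form as many disjoint pairs of parallel edges as possible, and put one edge of each pair on each side. The remaining edges form a simple graph. Split it in linear time along Euler tours, so that at every vertex the two degrees differ by at most $2$ (see~\cite[Theorem 2]{EK}). On each side, a degree $y$ becomes at most $y/2+1$, and a multiplicity $y$ becomes at most $(y+1)/2$.

Repeat this for $h$ levels, discarding isolated vertices. In each final part, a degree $y$ has become at most $y/2^h+2$, and a multiplicity $y$ has become at most $y/2^h+1$. So the maximum degree is at most $x+2$. An odd set $S$ with $p\ge3$ vertices satisfies both
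\[
2e(S)\le x(p-1)+p(p-1)\qquad\text{and}\qquad 2e(S)\le(x+2)p .
\]
Use the first bound if $p-1\le\sqrt{x+2}$, and the second otherwise. In both cases
\[
\frac{2e(S)}{p-1}\le x+2+\sqrt{x+2}\le x+4\sqrt x,
\]
since $x\ge1$. The degrees are integers that are also at most $x+4\sqrt x$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $\nu$ be the vector of multiplicities of $P$, indexed by the edges of the underlying simple graph. By Theorem~\ref{thm:tools}(1), $\nu/k$ lies in the matching polytope of that graph. A rational point of the matching polytope can be written in polynomial time as a convex combination of affinely independent vertices~\cite{GLS}. So in $\poly(p,\log k)$ time we obtain at most $p^2$ matchings $M_i$ and coefficients $\lambda_i\ge0$ with
\[
\nu=\sum_i\lambda_i\mathbf 1_{M_i},\qquad\sum_i\lambda_i=k .
\]
Put $\theta=1/(k-\Delta(P))$, and write $(1-\theta)\lambda_i=a_i+\varphi_i$, where $a_i$ is an integer and $0\le\varphi_i<1$. For each $i$, remove $a_i$ edge-disjoint copies of $M_i$ from $P$, and give each copy its own color.

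The remaining multigraph $P'$ has multiplicity vector $\nu'$, and $k'$ colors remain, where
\[
\nu'=\sum_i(\lambda_i-a_i)\mathbf 1_{M_i}=\theta\nu+\sum_i\varphi_i\mathbf 1_{M_i},
\qquad
k'=\sum_i(\lambda_i-a_i)=\theta k+\sum_i\varphi_i .
\]
Thus $\nu'$ is a nonnegative combination of matchings with total coefficient $k'$, which gives $\Gamma(P')\le k'$. Moreover,
\[
\Delta(P')\le\theta\Delta(P)+\sum_i\varphi_i=k'-1 .
\]
Theorem~\ref{thm:gs} therefore colors $P'$ with the remaining $k'$ colors. Since $k'\le\theta k+p^2$ and $P'$ has at most $pk'$ edges, this takes $\poly(p,\theta k)$ time.
\end{proof}

\end{document}
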